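# The limit constant in Euclidean bipartite matching with a nonuniform distribution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the optimal matching of two independent samples from a distribution on $\mathbb R^d$, and the optimal transport of one sample to the distribution itself. We prove that the normalized cost converges for nonuniform distributions, with the same constant as in the uniform case. The constant is given by a variational formula over correctors.

## 1. Introduction

The random Euclidean matching problem is set up as follows. Fix a norm $\|\cdot\|$ on $\mathbb R^d$ and an exponent $p>0$. For finite measures $\alpha,\alpha'$ of equal mass put
$$\mathcal T(\alpha,\alpha')=\inf_\pi\int\|x-y\|^p\,\pi(dx,dy),$$
where $\pi$ ranges over measures with marginals $\alpha$ and $\alpha'$. Let $\mu$ be a probability measure on $\mathbb R^d$, and let $f$ be the density of its absolutely continuous part. Let $X_1,Y_1,X_2,Y_2,\dots$ be independent with law $\mu$, and put $\xi_n=\sum_{i\le n}\delta_{X_i}$. We treat two models together.

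- In the *two-sample model*, $\eta_n=\sum_{i\le n}\delta_{Y_i}$. Then $\mathcal T(\xi_n,\eta_n)=\min_\sigma\sum_i\|X_i-Y_{\sigma(i)}\|^p$, with the minimum over permutations.
- In the *one-sample model*, $\eta_n=n\mu$. For $p\ge1$, $n^{-1}\mathcal T(\xi_n,\eta_n)$ is then the $p$th power of the Wasserstein distance between $\mu$ and its empirical measure.

Near a point $z$ the sample has spacing of order $(nf(z))^{-1/d}$. This suggests the quantities
$$M_n=n^{p/d-1}\,\mathcal T(\xi_n,\eta_n),\qquad I(\mu)=\int_{\{f>0\}}f^{1-p/d}\,dz .$$
The question is whether there is a constant $\beta$, independent of $\mu$, such that
$$M_n\longrightarrow\beta\,I(\mu).\tag{1.1}$$
For the traveling salesman problem on a single sample, the corresponding formula is the theorem of Beardwood, Halton, and Hammersley [5].

Earlier work separates into the uniform and nonuniform cases. For the uniform law on a cube, convergence is due to Dobrić and Yukich [9] and Boutet de Monvel and Martin [6] for $p=1$ and $d\ge3$. Barthe and Bordenave [4] and Dereich, Scheutzow, and Schottstedt [8] treated $p<d/2$, and Goldman and Trevisan [11] all $p\ge1$ in $d\ge3$. In the plane with $p\ge1$ the cost carries an extra logarithm [1], and for $p=2$ its limit was found in [3] and [2].

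For nonuniform laws, (1.1) was stated in [9] for $p=1$, but Barthe and Bordenave [4] found a gap in the proof of the lower bound. Both [4] and [8] prove the upper bound in (1.1). They prove the lower bound only with a second, possibly smaller constant, which comes from a problem where mass may be exchanged with the boundary of a cube. Equality of the two constants is left open in [4] and conjectured in [8]. The estimates were later extended to larger exponents and to unbounded supports in [12] and [7]. We are not aware of a proof of (1.1) even for $d=3$, $p=1$, and a density that takes two positive values. This paper proves the lower bound with the correct constant for every $\mu$, and with it (1.1).

The method comes from large deviations for random walk in random environment. Rassoul-Agha and Seppäläinen [16], following Kosygina, Rezakhanlou, and Varadhan [15], Rosenbluth [17], and Yilmaz [19], match two bounds by enlarging the class of test functions in a dual problem. They admit *correctors*, which are limits of conditional expectations of gradients. Convexity preserves the dual inequality in the limit. The ergodic theorem then shows that a corrector grows sublinearly, so that it produces no boundary term. We apply this idea to Kantorovich potentials. They yield a corrector that certifies the full cost, and sublinearity allows us to cut it off inside each small cube.

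Some conventions follow. We write $W=\mathcal T^{1/p}$ when $p\ge1$. It satisfies the triangle inequality, and
$$\mathcal T(c\alpha,c\alpha')=c\,\mathcal T(\alpha,\alpha'),\qquad \mathcal T(\alpha+\nu,\alpha'+\nu)\le\mathcal T(\alpha,\alpha').$$
The symbol $|A|$ denotes cardinality or Lebesgue measure. A *cube of level $k$* is a translate in $\mathbb Z^d$ of $Q_k=\{0,\dots,2^k-1\}^d$. It splits uniquely into cubes of any lower level. For a function $u$ on a cube $Q$, $u_Q$ is its average and $u(Q)$ its sum. Constants $C$ may change from line to line. For Kantorovich duality we refer to [18, Chapter 1].

## 2. Main result

Throughout we assume
$$d\ge3\ \text{ and }\ p>0,\qquad\text{or}\qquad d\le2\ \text{ and }\ 0<p<d/2.\tag{2.1}$$
This is the range in which the cost for the uniform law has order $n^{1-p/d}$. One part of the theorem also uses the following hypothesis.

**(U)** The measure $\mu$ is absolutely continuous and is carried by a bounded, connected, open Lipschitz set $U$, on which $0<\inf f\le\sup f<\infty$.

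No continuity of $f$ is required.

**Theorem 2.1.** *Assume (2.1). In each model there is a constant $\beta\in(0,\infty)$, depending only on $d$, $p$, and the norm, with the following properties.*

*(a) For every probability measure $\mu$ on $\mathbb R^d$, almost surely $\liminf_n M_n\ge\beta I(\mu)$.*

*(b) Under (U), $M_n\to\beta I(\mu)$ in $L^1$.*

Part (b) identifies $\beta$ as the constant of the uniform law on the unit cube. A variational formula for it appears in (6.1). Combined with the known upper bounds, part (a) covers singular and unbounded laws.

**Corollary 2.2.** *Let the norm be Euclidean and $p<d/2$.*

*(a) In the two-sample model, suppose $\int\|x\|^r d\mu<\infty$ for some $r>4dp/(d-2p)$. Then $M_n\to\beta I(\mu)$ almost surely.*

*(b) In the one-sample model, suppose $p\ge1$ and $\int\|x\|^rd\mu<\infty$ for some $r>dp/(d-p)$. If $p=1$ or $f$ is Riemann integrable, then $M_n\to\beta I(\mu)$ in $L^1$.*

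Part (a) contains the formula stated in [9].

The constant also solves two related problems. For $\mu$ uniform on $[0,1]^d$ define the boundary functional
$$M_n^\partial=n^{p/d-1}\inf_{\nu,\nu'}\mathcal T(\xi_n+\nu,\eta_n+\nu'),$$
where $\nu,\nu'$ are measures of equal finite mass on $\partial[0,1]^d$. Next, consider a unit rate Poisson process together with either an independent copy (two-sample model) or Lebesgue measure (one-sample model). An *invariant coupling* is a random measure $\pi$ with these marginals whose law is invariant under the maps $(x,y)\mapsto(x+z,y+z)$. Such couplings are studied in [13] and [14].

**Theorem 2.3.** *Let $d\ge3$ and $p\ge1$. Then $M_n^\partial\to\beta$ in $L^1$, and*
$$\beta=\min_{\pi\text{ invariant}}E\int_{[0,1)^d\times\mathbb R^d}\|x-y\|^p\,d\pi .$$

**Remark 2.4.** Some connectedness is needed in Theorem 2.1(b). If $\mu$ is uniform on two separated cubes, a mass of order $\sqrt n$ must cross the gap. Hence $EM_n\to\infty$ when $p>d/2$.

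**Remark 2.5.** The proof uses linear programming duality. It does not address the bipartite traveling salesman problem, for which [4] leaves the same question open.

Here are two examples. If $p=d\ge3$ and (U) holds, the limit is $\beta|U|$ whatever the density. If $\mu$ is standard Gaussian, the norm is Euclidean, and $p<d/2$, the two-sample limit is $\beta\,(2\pi)^{p/2}(d/(d-p))^{d/2}$.

## 3. The lattice problem and the plan of the proof

In Sections 3–6 we take $p\ge1$, so that $d\ge3$. Appendix B gives the changes for $p<1$. The lower bound uses no hypothesis on $\mu$. The upper bound uses (U) to estimate the gradient of a potential and to extend the potential outside $U$. The condition $d\ge3$ makes the contribution of large scales small.

Set $m=\max(p,2)$ and $q=m/(m-1)$. Note that $q>1$ and $(p-1)q\le p$. For $V\subset\mathbb Z^d$, $u:V\to\mathbb R$, and $y\in V$, define
$$G^V_u(y)=\sup_{x\in V}\{u(x)-u(y)-\|x-y\|^p\}\ge0,\qquad \mathcal E_V(u)=\sum|u(x)-u(x')|^q .$$
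The sum is over nearest-neighbor edges $\{x,x'\}$ in $V$.

Given nonnegative masses $(a_x)$ and $(b_x)$ on $\mathbb Z^d$, we always write $\zeta=a-b$. Suppose the total masses are finite and equal, and $u$ is bounded. Integrating $u(x)-u(y)\le\|x-y\|^p+G_u^{\mathbb Z^d}(y)$ against a coupling gives
$$\mathcal T(a,b)\ge\sum_x\zeta_xu(x)-\sum_yb_y\,G^{\mathbb Z^d}_u(y).\tag{3.1}$$

The first sum in (3.1) is not a local function of the gradient of $u$. To localize it, put
$$B_Q(u)=\sum_{x\in Q}\zeta_x\,(u(x)-u_Q).$$
The next lemma is a dual form of the dyadic estimates in [1] and [8]. It is proved in Appendix A.

**Lemma 3.1.** *Let $Q$ be a cube of level $K$. Let $\zeta$ and $u$ be random, with arbitrary dependence, and suppose that*
$$\big(E|\zeta(R)|^m\big)^{1/m}\le A|R|^{1/2}\quad\text{for every cube }R.\tag{3.2}$$
*For $0\le k\le K$, with $R$ running over the level $k$ cubes into which $Q$ splits,*
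$$E\Big|B_Q(u)-\sum_RB_R(u)\Big|\le CA\,2^{-k(d/2-1)}\,|Q|^{1/m}\big(E\,\mathcal E_Q(u)\big)^{1/q}.$$

For $k=0$ the sum over $R$ vanishes. In our applications $\zeta(R)$ is a centered Poisson or binomial count of mean at most $C|R|$, or a difference of two such variables. Condition (3.2) then follows from Rosenthal's inequality.

We now define the infinite-volume problem. Let $\Omega=(\mathbb R_+^2)^{\mathbb Z^d}$, with coordinates $\omega_x=(a_x,b_x)$ and shifts $(\tau_z\omega)_x=\omega_{x+z}$. For $t>0$, let $\mathbb P_t$ be the product measure under which each $a_x$ is Poisson with mean $t$. In the two-sample model $b_x$ is an independent copy of $a_x$, and in the one-sample model $b_x=t$.

**Definition 3.2.** A measurable function $F:\Omega\times\mathbb Z^d\to\mathbb R$ is a *corrector*, written $F\in\mathcal K_t$, if

(i) $\|F\|_q^q:=\sum_{i=1}^d\mathbb E_t|F(\omega,e_i)|^q<\infty$;

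(ii) $F(\omega,x+y)=F(\omega,x)+F(\tau_x\omega,y)$ for all $x,y$ and $\mathbb P_t$-a.e. $\omega$.

We abbreviate $F(x)=F(\omega,x)$ and put $P_k(F)=|Q_k|^{-1}\mathbb E_tB_{Q_k}(F)$. By stationarity and Lemma 3.1, the limit $P(F)=\lim_kP_k(F)$ exists, and
$$|P(F)-P_k(F)|\le C\,2^{-k(d/2-1)}\|F\|_q.\tag{3.3}$$
The constant is uniform for bounded $t$. With the convention $0\cdot\infty=0$, define
$$G_F(\omega)=\sup_x\{F(\omega,x)-\|x\|^p\},\qquad J_t(F)=P(F)-\mathbb E_t[b_0G_F],$$
and
$$\Lambda(t)=\sup_{F\in\mathcal K_t}J_t(F).\tag{3.4}$$
The functional $J_t$ is concave. Taking $F=0$ shows that $\Lambda(t)\ge0$.

We compare $M_n$ with this problem on a grid of mesh $hn^{-1/d}$. For $h>0$ and a Borel function $\ell:(0,\infty)\to[0,\infty]$, write
$$I_h(\ell)=h^{p-d}\int_{\{f>0\}}\ell(h^df(z))\,dz .$$

**Theorem 3.3.** *Let $h>0$.*

*(a) If $\ell\le\Lambda$, then for every $\mu$, almost surely*
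$$\liminf_nM_n^{1/p}\ge I_h(\ell)^{1/p}-Ch.$$

*(b) Assume (U). Then $\limsup_nEM_n<\infty$, and if $\ell\ge\Lambda$, then*
$$\limsup_n(EM_n)^{1/p}\le I_h(\ell)^{1/p}+C_Uh.$$

*The constants $C$ and $C_U$ depend only on $d$, the norm, and (for $C_U$) the set $U$.*

Section 4 proves (a) and Section 5 proves (b). Section 6 lets $h\to0$.

## 4. Lower bound

We first show that the supremum in (3.4) can be restricted to sublinear correctors.

**Lemma 4.1.** *For each $F\in\mathcal K_t$ there is $F'\in\mathcal K_t$ with $J_t(F')\ge J_t(F)$ and $\mathbb E_t|F'(x)|=o(\|x\|)$ as $x\to\infty$.*

*Proof.* Let $\check\omega_x=\omega_{-x}$ and $\check F(\omega,x)=F(\check\omega,-x)$. The map $\omega\mapsto\check\omega$ preserves $\mathbb P_t$, and it sends $\tau_x\omega$ to $\tau_{-x}\check\omega$. Hence $\check F\in\mathcal K_t$. The norm is symmetric and $-Q_k$ is a translate of $Q_k$, so $J_t(\check F)=J_t(F)$. Property (ii) gives $\mathbb E_t\check F(x)=\mathbb E_tF(-x)=-\mathbb E_tF(x)$.

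Thus $F'=(F+\check F)/2$ has mean zero, and $J_t(F')\ge J_t(F)$ by concavity. Each $\tau_{e_i}$ is ergodic, so the $L^1$ ergodic theorem gives $\mathbb E_t|F'(je_i)|=o(|j|)$. Finally, (ii) and stationarity give $\mathbb E_t|F'(x)|\le\sum_i\mathbb E_t|F'(x_ie_i)|$. ∎

Fix $\varepsilon\in(0,1/2]$ and set $\theta=\sup_{r\ge0}(2\varepsilon r-r^p)$. Then $\theta\to0$ as $\varepsilon\to0$. For a cube $Q$ let $\rho_Q(x)=\min_{y\in\mathbb Z^d\setminus Q}\|x-y\|$, and define
$$D_Q=\max\Big\{\sum_{x\in Q}\zeta_xu(x)-\sum_{y\in Q}b_yG^Q_u(y)\ :\ |u|\le\varepsilon\rho_Q\text{ on }Q\Big\}.\tag{4.1}$$
This is a nonnegative function of the masses in $Q$. If $Q$ has level $K$, it is Lipschitz for the $\ell^1$ distance between masses, with constant $C2^K$.

**Lemma 4.2.** *For every $t>0$,*
$$\liminf_{K\to\infty}|Q_K|^{-1}\mathbb E_tD_{Q_K}\ge\Lambda(t)-t\theta.$$

*Proof.* Take $F\in\mathcal K_t$ with $J_t(F)>-\infty$. By Lemma 4.1 we may assume that $\mathbb E_t|F(x)|=o(\|x\|)$. On $Q=Q_K$ use the truncation
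$$u=(F\wedge\varepsilon\rho_Q)\vee(-\varepsilon\rho_Q),$$
a device familiar from variational homogenization. Since $\rho_Q$ is 1-Lipschitz,
$$u(x)-u(y)\le\max\{F(x)-F(y),\,\varepsilon\|x-y\|\}.\tag{4.2}$$
Therefore $G_u^Q(y)\le G_F(\tau_y\omega)+\theta$, and
$$\mathbb E_t\sum_{y\in Q}b_yG^Q_u(y)\le|Q|\big(\mathbb E_t[b_0G_F]+t\theta\big).\tag{4.3}$$

For the other sum in (4.1), write $\sum_Q\zeta_xu(x)=B_Q(u)+u_Q\zeta(Q)$. The last term has absolute mean at most $C2^K|Q|^{1/2}$, which is $o(|Q|)$ because $d\ge3$. By (4.2), $\mathbb E_t\mathcal E_Q(u)\le C|Q|$, with $C$ depending on $F$. Lemma 3.1 then gives, for fixed $k$,
$$\mathbb E_t\sum_{x\in Q}\zeta_xu(x)\ge\sum_R\mathbb E_tB_R(u)-C2^{-k(d/2-1)}|Q|-o(|Q|).\tag{4.4}$$

Call a level $k$ cube $R$ *bad* if $u\ne F$ somewhere on $R$. For fixed $\sigma>0$, uniformly over $x\in Q$ with $\rho_Q(x)\ge\sigma2^K$,
$$\mathbb P_t\{u(x)\ne F(x)\}\le\frac{\mathbb E_t|F(x)|}{\varepsilon\sigma2^K}\longrightarrow0\qquad(K\to\infty).$$
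The remaining sites form a fraction at most $C\sigma$ of $Q$. Since $\sigma$ is arbitrary, the expected fraction of bad cubes tends to zero.

If $R$ is not bad, then $B_R(u)=B_R(F)$. In all cases (4.2) gives
$$|B_R(u)-B_R(F)|\le C_k\Big(\sum_{x\in R}|\zeta_x|\Big)\big(1+\mathcal E_R(F)^{1/q}\big).$$
The variables on the right are identically distributed, and integrable by Hölder's inequality. Hence
$$\sum_R\mathbb E_tB_R(u)=|Q|P_k(F)+o(|Q|).$$
Insert this into (4.4) and subtract (4.3). Let $K\to\infty$ and then $k\to\infty$, and take the supremum over $F$. ∎

*Proof of Theorem 3.3(a).* Put $s=hn^{-1/d}$ and $\square_x=s(x+[0,1)^d)$. Let $a_x=\xi_n(\square_x)$ and $b_x=\eta_n(\square_x)$. Moving mass to the corners of the cells displaces it by at most $Cs$. The triangle inequality therefore gives
$$M_n^{1/p}\ge\big(h^pn^{-1}\mathcal T(a,b)\big)^{1/p}-Ch.\tag{4.5}$$

Tile $\mathbb Z^d$ by cubes $Q$ of level $K$. On each of them let $u$ be a maximizer in (4.1). If $x\in Q$ and $y\in Q'\ne Q$, then
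$$u(x)-u(y)\le\varepsilon\rho_Q(x)+\varepsilon\rho_{Q'}(y)\le2\varepsilon\|x-y\|.$$
Hence $G_u^{\mathbb Z^d}(y)\le G_u^{Q'}(y)+\theta$ for $y\in Q'$. By (3.1),
$$\mathcal T(a,b)\ge\sum_QD_Q-n\theta.\tag{4.6}$$
Changing one sample point changes $\sum_QD_Q$ by at most $C2^K$. The bounded differences inequality and the Borel–Cantelli lemma show that $n^{-1}\sum_Q(D_Q-ED_Q)\to0$ almost surely.

Let $Q(n,z)$ be the cube of the tiling one of whose cells contains $z\in\mathbb R^d$. Then
$$h^pn^{-1}\sum_QED_Q=h^{p-d}\int|Q_K|^{-1}ED_{Q(n,z)}\,dz .$$
The Lebesgue differentiation theorem for measures shows that, for a.e. $z$, we have $n\mu(\square_x)\to h^df(z)$ uniformly over $x\in Q(n,z)$. When $f(z)>0$, the masses in $Q(n,z)$ therefore converge in distribution to those in $Q_K$ under $\mathbb P_{h^df(z)}$. Since $D_Q$ is continuous and nonnegative, Fatou's lemma and (4.6) give, almost surely,
$$\liminf_nh^pn^{-1}\mathcal T(a,b)\ge h^{p-d}\int_{\{f>0\}}|Q_K|^{-1}\mathbb E_{h^df(z)}D_{Q_K}\,dz-h^p\theta .$$
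Let $K\to\infty$. By Fatou's lemma and Lemma 4.2, the limit inferior of the right side is at least $I_h(\ell)-2h^p\theta$. Now let $\varepsilon\to0$ along a sequence and use (4.5). ∎

## 5. Upper bound

We build a corrector from optimal potentials. These are poorly controlled in the gaps of the sample, so we first add a small continuous background to both measures. The background is removed at the end of the section.

Assume (U), fix $h$, and let $s=hn^{-1/d}$. Dilate space by $1/s$. Write $\xi,\eta,\lambda$ for the images of $\xi_n,\eta_n,n\mu$, and put $U_n=U/s$. Then $M_n=h^pn^{-1}\mathcal T(\xi,\eta)$, and $\lambda$ has density $h^df(s\,\cdot)$ on $U_n$. Let
$$V=\{x\in\mathbb Z^d:\ x+[0,1)^d\subset U_n\}.$$
We have $|V|\sim|U|n/h^d$, and only $o(n)$ sites lie within any fixed distance of $\partial U_n$.

Because $U$ is Lipschitz, for large $n$ there is a measurable map $\kappa:U_n\to V$ with $\|\kappa(z)-z\|\le C_U$ and $\kappa=x$ on $x+[0,1)^d$ for $x\in V$. For a measure $\alpha$ on $U_n$, let $S\alpha$ have constant density $\alpha(\kappa^{-1}\{x\})$ on $x+[0,1)^d$, for each $x\in V$. If $\alpha$ has mass $n$, then
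$$W(\alpha,S\alpha)\le C_Un^{1/p}.\tag{5.1}$$

Set $a_x=\xi(\kappa^{-1}\{x\})$ and $b_x=\eta(\kappa^{-1}\{x\})$, with $a_x=b_x=0$ outside $V$. These masses have bounded means, so (3.2) holds. Also $\sum_x\zeta_x=0$. For $\delta\in(0,1]$ define
$$\mathcal T_\delta=\mathcal T(S\xi+\delta\lambda,\ S\eta+\delta\lambda).$$
In the next two lemmas $C$ may depend on $\mu$, $h$, and $\delta$.

**Lemma 5.1.** *There is a random function $u$ on $\mathbb Z^d$ such that*
$$\mathcal T_\delta\le\sum_x\zeta_xu(x)-\sum_{y\in V}b_yG_u^V(y)\tag{5.2}$$
*and*
$$E\mathcal T_\delta+E\,\mathcal E_{\mathbb Z^d}(u)\le Cn.\tag{5.3}$$

*Proof.* Write $\alpha=S\xi+\delta\lambda$ and $\alpha'=S\eta+\delta\lambda$. For each $n$ this pair takes finitely many values, so the choices below are measurable. Kantorovich duality provides an optimal plan $\pi$ and Lipschitz functions $\phi,\psi$ on $\overline{U_n}$ such that
$$\phi(x)-\psi(y)\le\|x-y\|^p\quad\text{for all }x,y,\tag{5.4}$$
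with equality $\pi$-almost everywhere.

The measure $\alpha$ is absolutely continuous. So for $\pi$-a.e. $(x,y)$ the function $\phi$ is differentiable at $x$, and $\phi-\|\cdot-y\|^p$ has a maximum there. This gives $|\nabla\phi(x)|\le C\|x-y\|^{p-1}$. Since $(p-1)q\le p$ and the density of $\alpha$ is bounded below on $U_n$,
$$\int_{U_n}|\nabla\phi|^q\,dx\le C\int(1+\|x-y\|^p)\,d\pi\le C(n+\mathcal T_\delta).$$

By the Poincaré inequality and the Sobolev extension theorem on $U$, the function $\phi$ extends to $\mathbb R^d$ with
$$\int_{\mathbb R^d}|\nabla\phi|^q\le C\int_{U_n}|\nabla\phi|^q.$$
The constant is unchanged by dilation. Let $u(x)$ be the average of $\phi$ over $x+[0,1)^d$. Then
$$\mathcal E_{\mathbb Z^d}(u)\le C(n+\mathcal T_\delta).\tag{5.5}$$

For $y\in V$ let $\bar\psi(y)$ be the corresponding average of $\psi$. Apply (5.4) to $(x+w,y+w)$ and average over $w\in[0,1)^d$. This gives $u(x)-\bar\psi(y)\le\|x-y\|^p$ for $x,y\in V$, that is, $\bar\psi(y)-u(y)\ge G^V_u(y)$. Moreover $\psi\ge\phi$ by (5.4), and $\alpha'\ge S\eta$. Hence
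$$\mathcal T_\delta=\int\phi\,d(\alpha-\alpha')-\int(\psi-\phi)\,d\alpha'\le\sum_x\zeta_xu(x)-\sum_{y\in V}b_y\big(\bar\psi(y)-u(y)\big),$$
which proves (5.2).

Choose a cube $Q\supset V$ with $|Q|\le Cn$. Since $\zeta(Q)=0$, we have $\sum_x\zeta_xu(x)=B_Q(u)$. Lemma 3.1 with $k=0$ and (5.5) give
$$E\mathcal T_\delta\le Cn^{1/m}(n+E\mathcal T_\delta)^{1/q}.$$
As $E\mathcal T_\delta$ is finite and $q>1$, this implies (5.3). ∎

The next lemma adapts the construction of correctors in [16, Section 5].

**Lemma 5.2.** *If $\ell\ge\Lambda$, then $\limsup_nh^pn^{-1}E\mathcal T_\delta\le I_h(\ell)$.*

*Proof.* **Step 1: localization.** Fix $k$ and $w\in Q_k$. For large $n$ there is a cube $Q\supset V$ with corner in $w+2^k\mathbb Z^d$ and $|Q|\le Cn$, where $C$ does not depend on $k$. Apply Lemma 3.1 to $Q$, use (5.3), and average over $w$:
$$E\sum_x\zeta_xu(x)\le|Q_k|^{-1}\sum_{x\in\mathbb Z^d}EB_{x+Q_k}(u)+C2^{-k(d/2-1)}n .$$
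Only $o(n)$ sites $x\notin V$ give a nonzero term. By Hölder's inequality and (5.3), their total contribution is $o(n)$.

Let $X$ be uniform on $V$ and independent of the samples. Then (5.2) gives
$$\frac{E\mathcal T_\delta}{|V|}\le\frac{EB_{X+Q_k}(u)}{|Q_k|}-E\big[b_XG^V_u(X)\big]+C2^{-k(d/2-1)}+o(1).\tag{5.6}$$

**Step 2: the local limit.** Consider the triple $(t,\omega,v)$ given by
$$t=\lambda(\kappa^{-1}\{X\}),\qquad\omega_z=(a_{X+z},b_{X+z}),\qquad v(z)=u(X+z)-u(X).$$
By (5.3), each $v(z)$ is bounded in $L^q$ uniformly in $n$. The laws of the triples are therefore tight in the product topology. Pass to a subsequence along which $E\mathcal T_\delta/|V|$ tends to its limit superior and the laws converge. Write $\mathbf E$ for expectation under the limit law. This law has three properties.

1. The variable $t$ is distributed as $h^df(Z)$ with $Z$ uniform on $U$. Given $t$, the field $\omega$ has law $\mathbb P_t$. Indeed, couple $X$ and $Z$ so that $Z/s\in X+[0,1)^d$ with probability tending to one. Lebesgue differentiation gives $\lambda(\kappa^{-1}\{X+z\})\to h^df(Z)$ in probability for each $z$. The multinomial counts then converge to independent Poisson counts.
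2. The law is invariant under $(t,\omega,v)\mapsto(t,\tau_z\omega,v(z+\cdot)-v(z))$. This follows from the convergence just noted and from $|V\triangle(V+z)|=o(|V|)$.
3. We have $\mathbf E|v(e_i)|^q\le C$ for each $i$.

The variables $B_{X+Q_k}(u)$ are uniformly integrable, because $\zeta$ has bounded moments of all orders and $q>1$. Their means therefore converge to $\mathbf EB_{Q_k}(v)$.

For fixed $r$, with probability tending to one,
$$G^V_u(X)\ge\max_{\|z\|\le r}\{v(z)-\|z\|^p\}\ge0.$$
Apply Fatou's lemma and then let $r\to\infty$. From (5.6) we obtain
$$\limsup_n\frac{E\mathcal T_\delta}{|V|}\le\frac{\mathbf EB_{Q_k}(v)}{|Q_k|}-\mathbf E\Big[b_0\sup_z\{v(z)-\|z\|^p\}\Big]+C2^{-k(d/2-1)}.\tag{5.7}$$

**Step 3: conditioning on the environment.** Define
$$F_t(\omega,z)=\mathbf E[v(z)\mid t,\omega].$$
By property 2, $\mathbf E[v(x+y)-v(x)\mid t,\omega]=F_t(\tau_x\omega,y)$. Together with properties 1 and 3, this shows that $F_t\in\mathcal K_t$ for almost every $t$ and that $\mathbf E\|F_t\|_q^q\le C$.

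The quantity $B_{Q_k}(v)$ is linear in $v$, with coefficients determined by $\omega$. Hence the first term on the right of (5.7) equals $\mathbf EP_k(F_t)$. Jensen's inequality gives
$$\mathbf E\Big[\sup_z\{v(z)-\|z\|^p\}\ \Big|\ t,\omega\Big]\ge G_{F_t}(\omega).$$
Let $k\to\infty$ in (5.7), using (3.3):
$$\limsup_n\frac{E\mathcal T_\delta}{|V|}\le\mathbf EJ_t(F_t)\le\mathbf E\,\ell(t)=\frac1{|U|}\int_U\ell(h^df(z))\,dz .$$
Since $|V|\sim|U|n/h^d$, the lemma follows. ∎

*Proof of Theorem 3.3(b).* We first bound $W(S\xi,\lambda)$ by an absorption argument of the kind used in [10]. Pass from $2S\xi$ to $2\lambda$ through $S\xi+\lambda$ and $S\lambda+\lambda$:
$$2^{1/p}W(S\xi,\lambda)\le W(S\xi,\lambda)+W(S\xi+\lambda,S\lambda+\lambda)+W(S\lambda,\lambda).$$
The middle term is $\mathcal T_1^{1/p}$ for the one-sample model. Thus (5.3) and (5.1) give $E\mathcal T(S\xi,\lambda)\le C_1n$, where $C_1$ does not depend on $\delta$. The same bound holds for $S\eta$, which either has the law of $S\xi$ or equals $S\lambda$. In particular $\limsup_n EM_n<\infty$.

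Next pass from $(1+\delta)S\xi$ to $(1+\delta)S\eta$ through $S\xi+\delta\lambda$ and $S\eta+\delta\lambda$:
$$W(S\xi,S\eta)\le\mathcal T_\delta^{1/p}+\delta^{1/p}\big(W(S\xi,\lambda)+W(\lambda,S\eta)\big).$$
Minkowski's inequality, (5.1), and Lemma 5.2 yield
$$\limsup_n(EM_n)^{1/p}\le I_h(\ell)^{1/p}+2h(C_1\delta)^{1/p}+C_Uh .$$
Let $\delta\to0$. ∎

## 6. Proof of Theorem 2.1

First let $\mu$ be uniform on the unit cube, and put $t=h^d$. Apply Theorem 3.3 with $\ell(t)=\Lambda(t)$, taking $\ell=0$ elsewhere in part (a) and $\ell=\infty$ elsewhere in part (b). With $\gamma(t)=t^{p/d-1}\Lambda(t)$, Fatou's lemma gives
$$\gamma(t)^{1/p}-Ct^{1/d}\le\liminf_n(EM_n)^{1/p}\le\limsup_n(EM_n)^{1/p}\le\gamma(t)^{1/p}+Ct^{1/d}.$$
The middle terms are finite and do not depend on $t$. Hence $\beta=\lim_nEM_n$ exists, and $|\gamma(t)^{1/p}-\beta^{1/p}|\le Ct^{1/d}$ for all $t>0$. In particular,
$$\beta=\lim_{t\to0}\ t^{p/d-1}\sup_{F\in\mathcal K_t}\Big\{P(F)-\mathbb E_t\Big[b_0\sup_x\big(F(x)-\|x\|^p\big)\Big]\Big\}.\tag{6.1}$$

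For a small constant $c>0$, an independent uniform point is at distance at least $cn^{-1/d}$ from $\{X_1,\dots,X_n\}$ with probability at least $1/2$. This gives $\beta>0$.

Now let $\mu$ be general. The functions
$$\ell_\pm(t)=t^{1-p/d}\big(\beta^{1/p}\pm Ct^{1/d}\big)_+^p$$
satisfy $\ell_-\le\Lambda\le\ell_+$, and
$$I_h(\ell_\pm)=\int_{\{f>0\}}f^{1-p/d}\big(\beta^{1/p}\pm Chf^{1/d}\big)_+^p\,dz .$$
Let $h\to0$ along a sequence. By monotone convergence $I_h(\ell_-)\to\beta I(\mu)$, so Theorem 3.3(a) proves Theorem 2.1(a).

Under (U) we also have $I_h(\ell_+)\to\beta I(\mu)$. Theorem 3.3(b) then gives $\limsup_n EM_n\le\beta I(\mu)$. For any finite $c\ge0$,
$$E|M_n-c|=EM_n-c+2E(c-M_n)_+.\tag{6.2}$$
With $c=\beta I(\mu)$, the last term tends to zero by part (a) and bounded convergence. This proves part (b). ∎

*Proof of Corollary 2.2.* The moment hypotheses imply $I(\mu)<\infty$ by Hölder's inequality. Under the hypotheses of part (a), [4, Theorem 2] states that $\limsup_n M_n\le\beta_0I(\mu)$ almost surely, where $\beta_0$ is the almost sure limit for the uniform law on the unit cube. Under those of part (b), [8, Theorem 2] states that $\limsup_n EM_n\le\beta_0I(\mu)$, where $\beta_0$ is the limit of $EM_n$ for that law. In each case $\beta_0=\beta$ by Theorem 2.1(b). Now apply Theorem 2.1(a), together with (6.2) for part (b). ∎

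*Proof of Theorem 2.3.* Clearly $M_n^\partial\le M_n$. Deleting transport from the boundary to itself, we may assume that $\nu$ and $\nu'$ have mass at most $n$. Repeat the proof of Theorem 3.3(a) with $u=0$ on every cube whose cells meet $\partial[0,1]^d$. The remaining variables $D_Q$ do not involve $\nu$ or $\nu'$. The error terms in (4.5) and (4.6) at most double, and the limit at each interior point $z$ is unchanged. Thus $\liminf_n M_n^\partial\ge\beta$ almost surely, and (6.2) gives convergence in $L^1$.

Let $\pi$ be an invariant coupling with mean cost $c<\infty$. Project it to the grid of mesh $h$ and put $t=h^d$. This gives a stationary coupling of masses $(a,b)$ with law $\mathbb P_t$. Its mean cost per site $c'$, in lattice units, satisfies $(h^{p-d}c')^{1/p}\le c^{1/p}+Ch$ by Minkowski's inequality.

Construct $u$ as in (4.6), using the same rule on every cube. It is bounded and stationary under $2^K\mathbb Z^d$, jointly with the coupling. Integrate
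$$u(x)-u(y)\le\|x-y\|^p+G_u^{Q_K}(y)+\theta$$
over the mass that arrives at sites $y\in Q_K$. By the mass transport principle,
$$c'\ge|Q_K|^{-1}\mathbb E_tD_{Q_K}-t\theta.$$
Lemma 4.2 gives $c'\ge\Lambda(t)$, and (6.1) gives $c\ge\beta$.

Conversely, take an optimal plan for the uniform law. Dilate it by $n^{1/d}$ and translate it by an independent uniform point of the dilated cube. These random measures have marginals of intensity at most one, so they are tight in the vague topology. Every limit point is translation invariant. The mean mass that leaves or enters a unit box over a distance greater than $r$ is at most $r^{-p}EM_n$. Hence the limit has the required marginals. By Fatou's lemma its mean cost is at most $\beta$. ∎

## Appendix A. Proof of Lemma 3.1

Suppose a cube $R'$ of level $j+1$ splits into cubes $R$ of level $j$. Then
$$B_{R'}(u)-\sum_RB_R(u)=\sum_R\zeta(R)\,(u_R-u_{R'}).\tag{A.1}$$
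The discrete Poincaré inequality gives $|u_R-u_{R'}|^q\le C2^{jq}2^{-jd}\mathcal E_{R'}(u)$. Now sum over all $2^{-jd}|Q|$ cubes $R$ of level $j$ in $Q$. By Hölder's inequality and (3.2),
$$E\sum_R|\zeta(R)|\,|u_R-u_{R'}|\le\big(2^{-jd}|Q|\big)^{1/m}A2^{jd/2}\cdot C2^j2^{-jd/q}\big(E\,\mathcal E_Q(u)\big)^{1/q}.$$
Since $1/m+1/q=1$, the powers of two combine to $2^{-j(d/2-1)}$. Sum over $k\le j<K$ and use $d\ge3$. ∎

## Appendix B. Concave costs

We prove Theorem 2.1 for $0<p<\min(1,d/2)$. Call a function $u$ *Hölder* if $|u(x)-u(y)|\le\|x-y\|^p$ for all $x,y$. In this range $\mathcal T$ itself satisfies the triangle inequality. It equals the maximum of $\int\phi\,d(\alpha-\alpha')$ over Hölder functions $\phi$ on $\mathbb R^d$.

For Hölder $u$ we have $|u_R-u_{R'}|\le C2^{jp}$ in (A.1). So Lemma 3.1 holds with right side $CA2^{-k(d/2-p)}|Q|$. Let $\mathcal K_t$ now consist of the correctors with $|F(x)|\le\|x\|^p$. Then $P(F)=\lim_kP_k(F)$ exists, $G_F=0$, and $\Lambda(t)=\sup_{F\in\mathcal K_t}P(F)$.

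**Upper bound.** In Section 5 take $\delta=0$, and let $u$ be the cell averages of an optimal Hölder potential. Then $u$ is Hölder and $\mathcal T(S\xi,S\eta)=\sum_x\zeta_xu(x)$, which has mean at most $Cn$. The proof of Lemma 5.2 applies with the terms involving $G$ omitted. The Hölder bound passes to $v$ and to $F_t$. Since $\mathcal T(\alpha,S\alpha)\le C_Un$, we obtain, for $\ell\ge\Lambda$,
$$\limsup_nEM_n\le I_h(\ell)+C_Uh^p.\tag{B.1}$$

**Lower bound.** Sublinear growth is too weak for a cutoff at order $\|x\|^p$. We average over scales instead.

**Lemma B.1.** *For $F\in\mathcal K_t$ and $\sigma>0$ there is a bounded measurable function $w$ on $\Omega$ such that $x\mapsto w(\tau_x\omega)$ is almost surely Hölder and $\mathbb E_t[\zeta_0w]\ge P(F)-\sigma$.*

*Proof.* Let $\pi_k$ be the law of the difference of two independent uniform points of $Q_k$. Put $w_k(\omega)=-\sum_y\pi_k(y)F(\omega,y)$. Stationarity gives $\mathbb E_t[\zeta_0w_k]=P_k(F)$. Also $|w_k|\le C2^{kp}$, and
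$$w_k(\tau_x\omega)-w_k(\omega)=F(x)-\sum_y\big(\pi_k(y-x)-\pi_k(y)\big)F(y).$$

Let $r=\|x\|>0$. If $r\ge2^k$, the bound on $w_k$ shows that this difference is at most $Cr^p(2^k/r)^p$ in absolute value. If $r<2^k$, then $\sum_y|\pi_k(y-x)-\pi_k(y)|\le Cr2^{-k}$, and $|F|\le C2^{kp}$ wherever the summand is nonzero. In that case the difference is at most $r^p(1+C(r/2^k)^{1-p})$ in absolute value.

The terms $(2^k/r)^p$ with $2^k\le r$ and $(r/2^k)^{1-p}$ with $2^k>r$ have a bounded sum over $k$, uniformly in $r$. So there is a constant $C_0$ such that, for every $N$, the function
$$w=(N+C_0)^{-1}\sum_{k=N}^{2N-1}w_k$$
has the Hölder property. As $N\to\infty$, $\mathbb E_t[\zeta_0w]\to P(F)$. ∎

Redefine $D_Q$ as the maximum of $\sum_Q\zeta_xu(x)$ over Hölder functions $u$ on $Q$ with $|u|\le\frac12\rho_Q^p$. Truncating $x\mapsto w(\tau_x\omega)$ between $\pm\frac12\rho_Q^p$ gives an admissible function. The truncation changes it only in a boundary layer of bounded thickness. Hence
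$$\liminf_K|Q_K|^{-1}\mathbb E_tD_{Q_K}\ge\Lambda(t).$$

Admissible functions on the cubes of a tiling combine to a Hölder function on $\mathbb Z^d$. Indeed, $\frac12\rho_Q(x)^p+\frac12\rho_{Q'}(y)^p\le\|x-y\|^p$ when $x\in Q$ and $y\in Q'\ne Q$. Thus (4.6) holds with $\theta=0$. The rest of the proof of Theorem 3.3(a) gives, for $\ell\le\Lambda$ and every $\mu$,
$$\liminf_nM_n\ge I_h(\ell)-Ch^p\quad\text{almost surely}.\tag{B.2}$$

As in Section 6, applying (B.1) and (B.2) to the uniform law shows that $\beta=\lim_n EM_n$ exists and that $|\gamma(t)-\beta|\le Ct^{p/d}$. The proof ends as before, with $\ell_\pm(t)=t^{1-p/d}(\beta\pm Ct^{p/d})_+$. ∎
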